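# Counting Knapsack Solutions Deterministically in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give a deterministic algorithm that approximates the number of $\{0,1\}$-solutions of a knapsack instance with $n$ items to within a factor $1+\varepsilon$ in time $\tilde O(n+\varepsilon^{-2})$, for weights of any size. The best earlier deterministic bound was $\tilde O(n^{2.4}\varepsilon^{-1.4})$. For every fixed $\gamma>0$ we also obtain time $\tilde O(n/\varepsilon+\varepsilon^{-1-\gamma})$, and time $\tilde O(n+\varepsilon^{-1-\gamma})$ when the weights have $(n/\varepsilon)^{o(1)}$ bits. The last bound matches the best randomized algorithm up to logarithmic factors.

## 1 Introduction

This paper shows that approximately counting knapsack solutions in near-linear time does not require randomness. Given $a\in\mathbb Z_+^n$ and $b\in\mathbb Z_+$, the problem #KNAP asks for the size $Z$ of the set $\mathsf{KNAP}(a,b)=\{x\in\{0,1\}^n: a\cdot x\le b\}$. It is #P-hard, so we look for an *$\varepsilon$-approximation*, a number between $Z$ and $(1+\varepsilon)Z$. Let $W=b+\sum_i a_i$.

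Gopalan, Klivans and Meka [GKM10] computed an $\varepsilon$-approximation deterministically in time $O(n^3\log W\log(n/\varepsilon)/\varepsilon)$. The current record, due to Jin, Park and Saha [JPS26], is $\tilde O(n^{2.4}\varepsilon^{-1.4})$. They ask whether the dependence on $n$ can be made quadratic or subquadratic. We make it nearly linear.

**Theorem 1.1** (deterministic counting for knapsack). *For every fixed $\gamma>0$ there are a constant $C$ and a deterministic algorithm that computes an $\varepsilon$-approximation of $|\mathsf{KNAP}(a,b)|$ in time*
$$\tilde O\Big(n+\varepsilon^{-1-\gamma}+\min\big\{\varepsilon^{-2},\ n/\varepsilon,\ \varepsilon^{-1-\gamma}\log^C W\big\}\Big).$$

Here $\tilde O$ hides powers of $\log(n/\varepsilon)$, with exponents depending on $\gamma$, and never hides $\log W$. As in earlier work, arithmetic on weights has unit cost. We need this only for adding, subtracting and comparing integers with $\log W+\tilde O(1)$ bits. The output is a floating-point number.

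**Corollary 1.2.** *An $\varepsilon$-approximation can be computed deterministically in time*

1. *$\tilde O(n+\varepsilon^{-2})$, for all weights;*
2. *$\tilde O(n/\varepsilon)$, for all weights, if $\varepsilon\ge n^{-O(1)}$;*
3. *$\tilde O(n+\varepsilon^{-1-\gamma})$, for any fixed $\gamma>0$, if $\log W\le (n/\varepsilon)^{o(1)}$.*

For the third item, use the first if $\varepsilon^{-2}\le n$. Otherwise $\log^CW=\varepsilon^{-o(1)}$, and Theorem 1.1 applies with $\gamma/2$.

The first item is optimal up to logarithmic factors whenever $\varepsilon\ge n^{-1/2}$. With $\gamma=0.4$, Theorem 1.1 improves on [JPS26] by a factor of at least $n^{1.4}$, up to logarithms, for all $n$, $\varepsilon$ and $W$.

We do not prove the third item without a hypothesis on $W$. The only obstacle is Proposition 5.1, which counts subsets of polylogarithmic size. Every other step takes time $\tilde O(n+\varepsilon^{-1-\gamma})$ for all weights.

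### 1.1 Outline of the Algorithm

**Tilting.** We work with a product distribution under which the solutions have inverse polynomial weight. Events of very small probability can then be ignored.

**Fourier Recovery.** Fourier coefficients along an arithmetic progression describe a distribution modulo some period. Distant mass that wraps around causes an error. We cannot compute this error, but we can compare its values for two periods. This lets us build a good period one small prime at a time.

**A Core with Short Weights.** The recovery step needs weights with few bits. We set aside *exceptional* items, of which a typical solution uses only $\tilde O(1)$. The remaining *core* weights are rounded to integer combinations of $\tilde O(1)$ numbers, which we find by greedy choices arranged in a butterfly network. The same choices certify that the rounding loses few solutions.

**Windows.** The error of the recovery step is proportional to the total mass of the measure. So we multiply the measure by a narrow window, whose mass can be charged to solutions lying just below it. Each Fourier coefficient of the windowed measure is a long sum, but only $\tilde O(1)$ of its terms matter, and we can find them by bisection.

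### 1.2 Related Work

Štefankovič, Vempala and Vigoda [SVV12] obtained time $\tilde O(n^3/\varepsilon)$ independently of [GKM10]. Gawrychowski, Markin and Weimann [GMW18] obtained $\tilde O(n^{2.5}\varepsilon^{-1.5})$. These algorithms and that of [JPS26] sparsify counting functions, as we do in Section 5.

Randomized schemes were given by Morris and Sinclair [MS04], Dyer [Dye03], and Feng and Jin [FJ25]. The closest work to ours is that of Chen, Ma, Mao and Zhang [CMMZ26], whose randomized algorithm takes time $O(n+\varepsilon^{-1-\gamma})$ for all weights. Several of our ingredients appear there:

- exponential tilting, which they credit to a randomized algorithm of Jin, Park and Saha;
- the division into a low-rank core and exceptional items, with Frank–Tardos compression of the core;
- periodized smooth windows at dyadic scales, and an entire-function expansion of the characteristic function;
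- a local limit theorem to control relative error.

Their algorithm uses randomness to choose the period, to find the core and to count the exceptional items. Our contribution is a deterministic method for each of these tasks, together with the windowing of Section 6.

Building a modulus from small primes is due to Chan and Lewenstein [CL15]. Fischer, Jin and Xu [FJX24] used it to approximate popular sums deterministically, and Section 3 adapts this idea to implicitly given measures. Section 4 uses the greedy dissociated sets of inverse Littlewood–Offord theory [TV09] and a Fourier argument in the style of Halász [Hal77].

## 2 Preliminaries

### 2.1 Conventions

We assume $1\le a_i\le b$, since heavier items can be dropped and each zero weight doubles $Z$. Put
$$L=\lceil\log_2(n/\varepsilon)\rceil,\qquad \delta=2^{-10L}.$$
Constants may depend on $\gamma$. It suffices to estimate $Z$ within a factor $1\pm O(\varepsilon)$. By decreasing $\varepsilon$ by a constant factor, we may assume that $L$ exceeds any given constant.

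An integer or rational is *short* if it has $\tilde O(1)$ bits. All weights and thresholds we create are linear combinations of the inputs, with short coefficients and a short common denominator. They are stored exactly. Multiplying one by a short integer, or finding a short approximation to the ratio of two, takes $\tilde O(1)$ additions and comparisons.

Other reals are computed to $\tilde O(1)$ bits, or to $B^{O(1)}$ bits when Theorem 3.1 is used with parameter $B$. They pass only through sums, FFTs and recurrences of length polynomial in $L$ or $B$, which lose polynomially many bits. All tests on such reals have slack.

### 2.2 Tools

**Fact 2.1** (nonuniform FFT, see [DR93]). *Given $N$ reals $x_j$ and coefficients $|c_j|\le1$, the sums $\sum_j c_je^{2\pi \mathrm i kx_j}$ for all $|k|\le K$ can be computed to $B\ge\log(NK)$ bits in time $(N+K)B^{O(1)}$. The same holds for evaluating a trigonometric polynomial of degree $K$ at $N$ points.*

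One rounds the points to a grid of spacing about $1/K$, expands the remaining factor in a Taylor series, and applies one FFT per term.

**Fact 2.2** ([LLL82], [Bab86]). *The following take deterministic polynomial time.*

1. *Given $y\in\mathbb Q^r$ and rational $0<\eta<1$, find an integer $1\le q\le 2^{r^2}\eta^{-r}$ and $u\in\mathbb Z^r$ with $\|qy-u\|_\infty\le\eta$.*
2. *Given a rational lattice of rank $r$ and a target, find a lattice point whose distance to the target is at most $2^{r/2}$ times the minimum.*

**Fact 2.3** (Selberg, see [Vaa85]). *There are continuous integrable functions $h_-\le \mathbf 1_{(0,1]}\le h_+$ with $\int h_-=1/2$ whose transforms $\int h_\pm(y)e^{-\mathrm i\theta y}dy$ vanish for $|\theta|\ge4\pi$.*

We need the compression of Frank and Tardos [FT87] in a form that also handles thresholds.

**Lemma 2.4.** *Given $\beta=(\beta_1,\dots,\beta_r)$ with $r=\tilde O(1)$, and a short integer $N$, we can compute in time $\tilde O(1)$ a vector $\beta'$ of short integers with the following property. From any $\tau$ we can compute in time $\tilde O(1)$ a short integer $\tau'$, equal to $0$ if $\tau=0$, such that*
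$$z\cdot\beta\le\tau\iff z\cdot\beta'\le\tau'\qquad\text{for all } z\in\mathbb Z^r,\ \|z\|_1\le N.$$
*Moreover, the nonzero values $|z\cdot\beta|$ for these $z$ lie in $\tilde O(1)$ intervals of the form $[2^j,2^{j+1}]$.*

*Proof.* Let $w_1=\beta$. While $w_j\ne0$, apply Fact 2.2(1) to a short approximation of $w_j/\|w_j\|_\infty$. This gives a short integer $q_j\ge1$ and an integer vector $u_j$ such that, with $\ell_j=\|w_j\|_\infty/q_j$,
$$w_{j+1}:=w_j-\ell_ju_j\quad\text{satisfies}\quad\|w_{j+1}\|_\infty\le\ell_j/(8N).$$
Zero coordinates stay zero and a largest coordinate becomes zero, so there are $J\le r$ steps.

Let $\tau_1=\tau$, let $y_j$ be the integer nearest to $\tau_j/\ell_j$, and let $\tau_{j+1}=\tau_j-y_j\ell_j$. We have $|z\cdot w_{j+1}|\le\ell_j/8$ and $|\tau_{j+1}|\le\ell_j/2$. Hence $z\cdot w_j-\tau_j$ has the sign of $z\cdot u_j-y_j$ when the latter is nonzero. Otherwise it equals $z\cdot w_{j+1}-\tau_{j+1}$. So we are comparing $(z\cdot u_j)_j$ with $(y_j)_j$ lexicographically, and $\tau_{J+1}$ breaks ties.

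All $|z\cdot u_j|$ are less than $H=1+N\max_j q_j$. If some $|y_j|\ge H$, we may therefore replace it by $\pm H$ and set the later digits and $\tau_{J+1}$ to zero. Now take
$$\beta'=\sum_j(4H)^{J-j}u_j,\qquad\tau'=\sum_j(4H)^{J-j}y_j-\mathbf 1[\tau_{J+1}<0].$$
Finally, if $j$ is the first index with $z\cdot u_j\neq0$, then $\ell_j/2\le|z\cdot\beta|\le H\ell_j$. □

### 2.3 The Tilted Distribution

For $\lambda\ge0$, let $\mu_\lambda$ choose each item independently with probability $p_i=1/(1+e^{\lambda a_i})$. Put
$$\Phi(\lambda)=e^{\lambda b}\prod_i(1+e^{-\lambda a_i}),\qquad\text{so that}\qquad\mu_\lambda(x)=e^{\lambda(b-a\cdot x)}/\Phi(\lambda).$$
Each solution has probability at least $1/\Phi(\lambda)$, and each non-solution has probability at most $1/\Phi(\lambda)$.

**Lemma 2.5.** *In time $\tilde O(n)$ we can find $\lambda>0$, with $\lambda b$ a short rational, such that $\Phi(\lambda)=O(n^2Z)$.*

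*Proof.* Let $\rho=Z/\min_\lambda\Phi(\lambda)\le1$ and $f(\lambda)=\mu_\lambda(\mathsf{KNAP}(a,b))$. Then $f(0)\le\rho$ and $f(\infty)=1$. Differentiating in each $p_i$ gives
$$f'(\lambda)=\sum_ia_i(1-p_i)\,\mu_\lambda\big(x_i=1,\ b<a\cdot x\le b+a_i\big).$$
The $i$th event consists of non-solutions, and deleting item $i$ shows that there are at most $Z$ of them. Its probability is thus at most $\min(\rho,e^{-\lambda a_i})$. Integrating,
$$1-\rho\le n\rho\,(1+\ln(1/\rho))\le2n\sqrt\rho,$$
so $\rho\ge(2n+1)^{-2}$.

As a function of $y=\lambda b$, $\ln\Phi$ is convex and $n$-Lipschitz. Its minimum lies in $[0,n]$, because $\Phi\ge e^y$ and $\Phi(0)=2^n$. Bisect on the derivative, computed to within $1/n$. Stop when the computed value has size at most $1/n$, or the interval has length at most $1/n$. This minimizes $\ln\Phi$ up to an additive constant. □

From now on we measure weights in units of $1/\lambda$, so that $\lambda=1$, and write $\mu$ and $\Phi$. We will modify the instance only by raising weights. The symbols $\mu$ and $p_i$ refer to the current weights, while $Z$ remains the original count. Raising weights decreases $\Phi$. Hence, at every stage, an event of probability $\tilde O(\delta)$ contains at most $\tilde O(\delta)\Phi\le\varepsilon Z$ solutions.

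The *mass* of a set $I$ of items is $p(I)=\sum_{i\in I}p_i$. Put $v_i=p_i(1-p_i)\ge p_i/2$. We use two standard bounds:
$$\mu\big(|x\cap I|>2p(I)+10L\big)\le\delta,\tag{2.1}$$
$$\big|\mathbb E\,e^{\mathrm i\sum_i\chi_ix_i}\big|\le\exp\Big(-\sum_iv_i(1-\cos\chi_i)\Big).\tag{2.2}$$

### 2.4 Rounding in Blocks

A *run* is a list of items in nondecreasing order of weight, cut into consecutive *blocks* of a common size $g$. The last block may be smaller. *Rounding* the run raises each weight to the largest weight in its block. This is the linear grouping of [FL81].

**Claim 2.6.** *Let $\mathcal F=\{x:a\cdot x\le s,\ |x|\le\kappa\}$ be nonempty, and let $x$ be uniform in $\mathcal F$.*

1. *If no item of $I$ is heavier than item $j$, then $\Pr[x_j=1]\le\mathbb E|x\cap I|/|I|$.*
2. *Rounding disjoint runs shrinks $\mathcal F$ by a fraction at most $\Pr[x\text{ meets the first block of a run with }g\ge2]$.*

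*Proof.* Exchanging $j$ for $i\in I$ shows that $\Pr[x_j=1]\le\Pr[x_i=1]$, which gives the first part. For the second, ignore runs with $g=1$, which do not change. If $x$ avoids the first blocks, move each of its items that lies in a run $g$ places down. This map is injective, and the rounded weight of the image is at most $a\cdot x$. □

## 3 Recovering a Distribution from Fourier Coefficients

Let $\nu$ be a nonnegative measure of total mass $\|\nu\|\le1$ on the integers in $[-2^B,2^B]$, where $B$ is sufficiently large. A *query of length $K$* specifies a rational $\xi$ with $O(B)$ bits. It returns the numbers $\sum_s\nu(s)e^{2\pi\mathrm ik\xi s}$ for $|k|\le K$, each to within $2^{-2B}$.

**Theorem 3.1.** *Let $2^{-B}\le\eta<1$, and let $T$ be a set of integers in $[-2^B,2^B]$. We can deterministically compute $\nu((-\infty,\tau])$ for all $\tau\in T$, to within $\eta\|\nu\|+2^{-B}$. This takes $B^{O(1)}$ queries of length $B^{O(1)}\eta^{-1-\gamma}$, and additional time $B^{O(1)}(|T|+\eta^{-1-\gamma})$.*

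*Proof.* Let $g(y)=e^{-y^2}$, $\Psi(y)=\pi^{-1/2}\int_{-\infty}^yg$, and $\psi(y)=\Psi(2y)-\Psi(y)$. Then $|\psi|\le g$, and telescoping gives
$$\mathbf 1[s\le\tau]=\frac12+\sum_{j=-B}^{3B}\psi\Big(\frac{\tau+1/2-s}{2^j}\Big)+O(2^{-2B}).$$
Fix $j$ and write $y=(\tau+1/2-s)/2^j$. It suffices to estimate $\sum_s\nu(s)\psi(y)$ to within $\eta\|\nu\|/(5B)+O(2^{-2B})$.

For $f\in\{g,\psi\}$ and an integer $Q\ge1$, define
$$U^f_Q(\tau)=\sum_s\nu(s)\sum_{l\in\mathbb Z}f(y-lQ),\qquad A_Q(\tau)=\sum_s\nu(s)\sum_{l\ne0}g(y-lQ).$$
By Poisson summation, $\sum_lf(y-lQ)=Q^{-1}\sum_k\hat f(k/Q)e^{2\pi\mathrm iky/Q}$. Both $\hat g$ and $\hat\psi$ are explicit and have Gaussian decay. So one query of length $QB$, followed by Fact 2.1, gives $U_Q^f$ on all of $T$ to within $O(2^{-2B})$.

The number $U^\psi_Q(\tau)$ differs from the desired sum by at most $A_Q(\tau)$. Also, $U_Q^g(\tau)-A_Q(\tau)$ does not depend on $Q$. We can therefore compare the errors of different moduli by comparing the values $U_Q^g(\tau)$.

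Let $c=\lceil3/\gamma\rceil$, and let $\mathcal P$ be the first $6B^{c+2}$ primes. All are at most $B^{c+3}$. Since $|y|\le2^{2B+2}$, terms with $|l|>2^{3B}$ are negligible. Every other $l\ne0$ has at most $3B$ prime factors. Hence
$$\sum_{q\in\mathcal P}A_{Qq}(\tau)\le3B\,A_Q(\tau)+2^{-2B}.\tag{3.1}$$

Start with $Q=1$, for which $A_Q\le2\|\nu\|$, and call every $\tau\in T$ active. In one stage, each active $\tau$ marks the $1/(2B)$ fraction of primes $q\in\mathcal P$ with the largest computed $U^g_{Qq}(\tau)$. Choose a prime $q$ with the fewest marks, deactivate the points that marked it, and replace $Q$ by $Qq$. At most a $1/(2B)$ fraction of the active points is lost. By (3.1), each survivor satisfies
$$A_{Qq}(\tau)\le B^{-c}A_Q(\tau)+O(2^{-2B}).$$

Run $t$ stages, where $t\le B$ is least with $2B^{-ct}\le\eta/(5B)$. At least half the points survive, and $U_Q^\psi$ is accurate enough at these points. Throughout,
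$$Q\le B^{(c+3)t}\le(10B^{c+1}/\eta)^{1+3/c}.$$
Repeating the procedure $O(B)$ times on the remaining points handles all of $T$. □

**Corollary 3.2.** *Suppose also that $\|\nu\|=1$ and that $\nu$ vanishes below a known integer $s_0$. Within the same bounds, with $|T|=O(1/\eta)$, we can compute a nondecreasing function with $O(1/\eta)$ steps that vanishes below $s_0$ and is everywhere within $O(\eta)$ of $\nu((-\infty,\tau])$.*

*Proof.* Run binary searches in parallel for all $1\le j\le1/\eta$. Search $j$ finds $\tau_j\ge s_0$ such that its estimate at $\tau_j$ is at least $j\eta$ and its estimate at $\tau_j-1$ is smaller. Output $\tau\mapsto\eta\,|\{j:\tau_j\le\tau\}|$. □

## 4 Finding a Core with Short Weights

In this section we prove the following statement. Together with Lemma 2.4, it lets us apply Theorem 3.1 to the core with $B=\tilde O(1)$.

**Proposition 4.1.** *In time $\tilde O(n+\varepsilon^{-1-\gamma})$ we can raise some weights, losing $O(\varepsilon Z)$ solutions, and split the items into an exceptional set of mass $\tilde O(1)$ and a core. The core weights are at most $\ln n+2$, and are given as short integer combinations of $\tilde O(1)$ common generators.*

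### 4.1 Blocks and Packets

Items of weight at least $\lceil\ln n\rceil$ have total mass at most $1$, and we make them exceptional. The others fall into at most $L$ classes $\{i:c\le a_i<c+1\}$, with $c$ an integer. In class $c$ we have $e^{-c}/6\le p_i\le e^{-c}$.

Make the lightest $\lceil e^c\rceil$ items of the class exceptional, or all of them if there are fewer. By (2.1), a uniformly random solution contains $O(L)$ of these items on average. By Claim 2.6(1), it contains any given other item of the class with probability $O(Le^{-c})$.

Round those other items as a run with block size $g=\lceil\varepsilon e^c/L^2\rceil$, and make an incomplete last block exceptional. If $g\geq2$, then $g\le2\varepsilon e^c/L^2$. So by Claim 2.6(2), all classes together lose $O(\varepsilon Z)$ solutions.

Fix a class, and put $\omega=ge^{-c}\le1$. Each remaining block has a single weight and has mass in $[\omega/6,\omega]$. Set
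$$k=\lceil12/\omega\rceil=\tilde O(1/\varepsilon),\qquad t=20L,\qquad\Gamma=2^t.$$
A *packet* is a list of $t$ blocks of the class, which we identify with its vector $P$ of weights. It is *$d$-separated* if $|z\cdot P|\ge d$ for all nonzero $z\in\{-1,0,1\}^t$.

**Lemma 4.2.** *If a class contains $k$ disjoint $d$-separated packets, with $d>0$, then $\mu(a\cdot x\in I)\le\delta$ for every interval $I$ of length $d$.*

*Proof.* Write $\max(0,1-|s|/d)=\int e^{\mathrm i\theta s}\,d\mathsf F(\theta)$, where $\mathsf F$ is the Fejér probability measure. Let $\varphi(\theta)=\mathbb E\,e^{\mathrm i\theta a\cdot x}$. Centering the triangle function on $I$ gives $\mu(a\cdot x\in I)\le2\int|\varphi|\,d\mathsf F$.

Apply (2.2), the AM–GM inequality, and the bound $e^{-y}\le1-y/3$ on $[0,2]$:
$$|\varphi(\theta)|\le\prod_P\exp\Big(-\frac1k\sum_{j}(1-\cos\theta P_j)\Big)\le\frac1k\sum_P\prod_{j}\frac{2+\cos\theta P_j}{3}.$$
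Each product on the right expands into terms $e^{\mathrm i\theta z\cdot P}$ with $z\in\{-1,0,1\}^t$. By separation, only $z=0$ survives integration. The probability is thus at most $2(2/3)^t\le\delta$. □

**Lemma 4.3.** *Given a set $X$ of at least $t$ blocks, we can find in time $\tilde O(|X|)$ a packet $P\subseteq X$ and a radius $d\ge0$ such that $P$ is $(d/\Gamma)$-separated, and each weight in $X$ is within $d$ of an explicit integer combination $z\cdot P$ with $\|z\|_\infty\le\Gamma$.*

*Proof.* Let $P$ be a list of fewer than $t$ weights. For a weight $u$, let $D(u)$ be the minimum of $|u-z\cdot P|$ over vectors $z$ with entries in $\{-1,0,1\}$. We first show how to find, in time $\tilde O(1)$, an integer vector $z$ with
$$\|z\|_\infty\le\Gamma,\qquad|u-z\cdot P|\le\Gamma D(u).$$

The last inequality is determined by signs of integer forms of $\ell_1$-norm at most $4t\Gamma$. By Lemma 2.4 we may therefore assume that $P$ and $u$ are short integers. For each power of two $y\in[1/\Gamma,2|u|+1]$, apply Fact 2.2(2) to the lattice $\{(z,z\cdot P/y)\}$ and the target $(0,u/y)$. When $y\ge D(u)$, the answer is within $2^{t/2}\sqrt t\le\Gamma/2$ of the target. If $D(u)>0$, a value $y\in[D(u),2D(u)]$ gives the required $z$. If $D(u)=0$, then $y=1/\Gamma$ does, by integrality. We keep the answer with the smallest residual $|u-z\cdot P|$ among those with $\|z\|_\infty\le\Gamma$.

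Now build $P$ in $t$ steps. At step $j$, append the unused block with the largest residual $d_j$. Let $d=\min_jd_j$. The step attaining this minimum supplies the required combinations. For a nonzero $z\in\{-1,0,1\}^t$ whose last nonzero entry has index $j$, we have $|z\cdot P|\ge d_j/\Gamma\ge d/\Gamma$. □

### 4.2 Proof of Proposition 4.1

We want one packet that approximately generates many blocks, and $k$ packets certifying that the approximation is harmless. Applying Lemma 4.3 to the whole class $k$ times would be too slow, so we apply it to small sets arranged in a butterfly. Put
$$h=\lceil1/\gamma\rceil,\qquad A'=\big\lceil(8(h+1)k)^{1/h}\big\rceil,\qquad A=8htA'.$$
Then $A^h=\tilde O(k)$ and $A'=O(k^\gamma)$.

Suppose the class has at least $tA^h$ unprocessed blocks. Split them evenly into chunks indexed by $[A]^h$, and apply Lemma 4.3 to each chunk. The resulting packets form level $0$.

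For $1\le l\le h$, level $l$ is indexed by $[A']^l\times[A]^{h-l}$. To construct it, take each group of $A$ packets of level $l-1$ whose indices differ only in coordinate $l$, and pool their blocks. Apply Lemma 4.3 to the pool $A'$ times, each time removing the packet returned. Coordinate $l$ indexes these new packets. Call a packet of level $l-1$ *spoiled* if one of its blocks was removed. At most a fraction $tA'/A=1/(8h)$ of that level is spoiled.

Take the $k$th largest radius in each level, and let $d^*$ be the maximum of these $h+1$ numbers. Packets within a level are disjoint, so there are $k$ disjoint $(d^*/\Gamma)$-separated packets. In each level, the fraction of packets with radius above $d^*$ is at most $k/(A')^h\le1/(8(h+1))$.

For $x\in[A]^h$ and $y\in[A']^h$, consider the path of packets indexed by
$$(y_1,\dots,y_l,x_{l+1},\dots,x_h),\qquad0\le l\le h.$$
Call it *good* if none of its packets is spoiled or has radius above $d^*$. For uniform $x$ and $y$, each packet on the path is uniform in its level, so the path is good with probability at least $3/4$. Hence some $y$ has good paths from at least half the chunks. We find it by counting good paths level by level.

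Compose the combinations of Lemma 4.3 along these paths. Every weight in those chunks becomes a short integer combination of packet $y$, plus an error of at most $(h+1)(t\Gamma)^hd^*$. Round this error up to a multiple of $d^*/(n\Gamma)$; nothing is needed if $d^*=0$. The multiple is short, so these weights now have $t+1$ generators. Since $d^*\le L$, each weight rises by at most $1$.

This round processes at least a quarter of the unprocessed blocks, in time $\tilde O(n+A^hA')=\tilde O(n+\varepsilon^{-1-\gamma})$. After $O(L)$ rounds, fewer than $tA^h$ blocks remain. Their mass is $\tilde O(k\omega)=\tilde O(1)$, and we make them exceptional. All classes together use $O(L^3)$ generators.

Let $d$ be the largest $d^*$ over all rounds and classes. The weight of any subset rises by at most $d/\Gamma$. So each solution lost in this step previously had weight in $(b-d/\Gamma,b]$. By Lemma 4.2, applied to the weights before this step, there are at most $\delta\Phi$ such solutions. □

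## 5 Counting Small Subsets

By (2.1), almost all solutions use $\tilde O(1)$ exceptional items. The next statement summarizes these items for all capacities at once.

**Proposition 5.1.** *Let $E$ be a set of items and let $\kappa=\tilde O(1)$. Let $N_E(s)$ count the subsets of $E$ with size at most $\kappa$ and weight at most $s$. We can compute a nondecreasing function $F$ with $\tilde O(1/\varepsilon)$ steps, satisfying $F(s)=(1\pm O(\varepsilon))N_E(s)$ for all $s$, in time*
$$\tilde O\big(n+\min\{\varepsilon^{-2},\ n/\varepsilon,\ \varepsilon^{-1-\gamma}\log^CW\}\big).$$

*Proof.* Sort $E$. For each power of two $R$, round the run of ranks $(R,2R]$ with block size $\lceil\varepsilon R/(\kappa L)\rceil$. By Claim 2.6, each run changes every value $N_E(s)$ by a fraction $O(\varepsilon/L)$. There remain $D=\tilde O(\min(n,1/\varepsilon))$ distinct weights.

Let $\eta=\varepsilon/(\kappa^2L)$. To *sparsify* a counting function, round its nonzero values down to powers of $1+\eta$. These values lie between $1/2$ and $2^{\tilde O(1)}$, so $\tilde O(1/\varepsilon)$ steps remain. We give two methods and use the faster.

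**First method.** Let the distinct weights be $u_1,\dots,u_D$, with multiplicities $n_1,\dots,n_D$. Let $F_{j,c}(s)$ count the $c$-subsets of weight at most $s$ that use only the first $j$ weights. Then $F_{j,0}(s)=\mathbf 1[s\ge0]$, and for $c\ge1$,
$$F_{j,c}(s)=\sum_{i\le j}\ \sum_{l=1}^c\binom{n_i}{l}F_{i-1,c-l}(s-lu_i).$$
For $c=1,\dots,\kappa$, compute the inner sums, then their sums over dyadic intervals of indices $i$, and then all prefix sums. Sparsify each result. A chain of dependencies contains $O(\kappa L)$ sparsifications, so the relative error is $O(\varepsilon)$. Output $\sum_cF_{D,c}$. The time is $\tilde O(D/\varepsilon)$.

**Second method.** Cut the sorted list into $O(\kappa L)$ ranges, where a range $J$ preceded by $R$ items has size $\max(1,\lfloor R/(2\kappa)\rfloor)$. The last range may be shorter. Let $F_c(s)$ count the $c$-subsets of the first $R$ items with weight at most $s$. Adding $J$ replaces $F_c$ by
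$$F_c+\sum_{l\ge1}F_{c-l}*H_l,$$
where $H_l$ is the counting measure of the weights of the $l$-subsets of $J$. If $|J|=1$, we compute this directly. Otherwise $R\ge4\kappa$. With $u$ the least weight in $J$, we claim that
$$\binom{|J|}{l}F_{c-l}(s-lu)\le F_c(s).\tag{5.1}$$

Indeed, a subset counted by $F_{c-l}(s-lu)$ can be extended by any $l$ further items among the first $R$. This gives $\binom{R-c+l}{l}$ subsets counted by $F_c(s)$, and each such subset arises at most $\binom cl$ times. Now (5.1) follows from
$$\binom{|J|}l\binom cl\le\frac{(R/2)^l}{l!}\le\binom{R-c+l}l.$$

Split the current approximation $\tilde F$ of $F_{c-l}$ into the $\tilde O(1)$ layers $\min(\tilde F,1)$ and $\min(\tilde F,2^j)-\min(\tilde F,2^{j-1})$, for $j\ge1$. Each layer is the distribution function of a measure with $\tilde O(1/\varepsilon)$ atoms. The layers that are positive at $s$ have total mass at most $2\tilde F(s)$.

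Apply Corollary 3.2 to the normalized convolution of each layer with $H_l$, taking $s_0$ to be the first atom of the layer plus $lu$. After clearing denominators, $B=O(\log W)+\tilde O(1)$. To answer a query, observe that the Fourier transform of $H_l$ is the $l$th elementary symmetric polynomial in the numbers $e^{2\pi\mathrm ik\xi a_i}$, $i\in J$. Newton's identities give it from power sums. Fact 2.1 computes these power sums, and the transform of the layer, from $\tilde O(1/\varepsilon)$ points.

Summed over the layers, the error at $s$ is $O(\eta)\binom{|J|}l\tilde F(s-lu)$. By (5.1), this is $O(\eta)F_c(s)$. Thus each range, followed by sparsification, adds relative error $O(\kappa\eta)$. The total error is $O(\varepsilon)$, and the time is $B^{O(1)}\varepsilon^{-1-\gamma}$. □

## 6 Windows for the Core

In this section $x$ ranges over subsets of the core, and $S=a\cdot x$. Core items satisfy $a_i\le L$ and $v_i\ge1/(30n)$.

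We want windows whose probability is comparable to that of the region just below them. Windows of width $1$ fail if $S$ is concentrated near a lattice. In that case we separate the lattice part of $S$ from the remainder, and use windows adapted to the remainder.

### 6.1 Separating the Lattice Part

**Lemma 6.1.** *In time $\tilde O(n)$, after making a further set of mass $\tilde O(1)$ exceptional, we can write*
$$S=\alpha M+wY,\qquad M=\sum_im_ix_i,\quad Y=\sum_iy_ix_i,$$
*with $m_i\in\mathbb Z$, $|m_i|,|y_i|\le3L$ and $0<w\le1$. The standard deviations $\sigma_M,\sigma_Y$ and the coefficients satisfy the following.*

(a) *$|m_i|\le\sigma_M/L^2$ and $|y_i|\le\sigma_Y/L^2$. Either $Y\equiv0$ or $\sigma_Y\ge L^2$. Also $\mathrm{Cov}(M,Y)=O(\delta\sigma_M\sigma_Y)$.*

(b) *Let $|\theta_1|\le\pi$, $|\theta_2|\le4\pi$ and $\chi_i=\theta_1m_i+\theta_2y_i$. Either all $|\chi_i|\le1$, or $\sum_iv_i(1-\cos\chi_i)\ge L^4$.*

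(c) *Either $M\equiv0$ and $w=1$, or $\sigma_Y=O(L^4)$. If $M\not\equiv0$, then $\alpha\ge1/4$.*

*Proof.* Let $V(\theta)=\sum_iv_i(1-\cos\theta a_i)$. The function $\sqrt{2V}$ is $L\sqrt n$-Lipschitz. Using Fact 2.1, evaluate it on a grid of spacing $1/(L\sqrt n)$ in $[1/L,4\pi]$. We either certify that $V\ge L^4$ on this interval, or find a point $\theta_0$ in it with $V(\theta_0)\le2L^4$.

In the first case take $M=0$, $w=1$ and $Y=S$. The inequality $V(1/L)\ge L^4$ gives $\sigma_Y\ge L^3$, and (a)–(c) follow.

In the second case let $\alpha_0=2\pi/\theta_0\in[1/2,2\pi L]$, and let $m_i$ be the integer nearest to $a_i/\alpha_0$. Then $0\le m_i\le3L$ and $\sum_iv_i(a_i-\alpha_0m_i)^2\le16L^6$. Repeat the following steps on the current core.

1. For each $m\ge1$ with $\sum_{i:m_i=m}v_i<L^{14}$, make the items with $m_i=m$ exceptional.
2. Choose $\alpha$ to minimize $s^2=\sum_iv_ir_i^2$, where $r_i=a_i-\alpha m_i$. Stop if all $|r_i|\le s/L^6$.
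3. Make the items with $|r_i|>s/L^7$ exceptional.

Each round removes mass $\tilde O(1)$. In step 2 we round the $v_i$ to relative precision $\delta$, so that $\alpha$ and the $r_i$ can be stored exactly. This accounts for the error term in the covariance.

Let $\alpha',s',r_i'$ be the values in the next round. Least squares gives $(\alpha'-\alpha)^2\sum_iv_im_i^2\le s^2$, where the sum is over the remaining items. By step 1, $|\alpha'-\alpha|m_i\le s/L^7$, and so $|r_i'|\le2s/L^7$. Hence the next round stops unless $s'<s/2$.

If some $m_j\ne0$, then $s$ is within a factor $2^{O(L)}$ of $\max_{i,j}|m_ja_i-m_ia_j|$. For one inequality use $m_ja_i-m_ia_j=m_jr_i-m_ir_j$, and for the other try $\alpha=a_j/m_j$. If all $m_j=0$, compare $s$ with $\max_ia_i$ instead. By Proposition 4.1 and the last assertion of Lemma 2.4, the nonzero values of $s$ lie in $\tilde O(1)$ dyadic intervals. So there are $\tilde O(1)$ rounds.

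At the end $s\le4L^3$. If $M\not\equiv0$, then $(\alpha-\alpha_0)^2L^{14}\le16L^6$, so $\alpha\ge1/4$. In that case divide the $m_i$ by their greatest common divisor, and multiply $\alpha$ by it. Take $w=s/L^4$, up to relative precision $\delta$, or $w=1$ if $s=0$. Put $y_i=r_i/w$. Then $|y_i|\le2/L^2$, and (a) and (c) hold.

For (b), note that $|\theta_2y_i|\le1/(2L)$. Suppose some $\theta_1m_i$ is farther than $1/L$ from $2\pi\mathbb Z$. Then the items sharing that value of $m_i$ contribute $\Omega(L^{12})$ to the sum. Otherwise $|\theta_1m_i-2\pi k_i|\le1/L$ for integers $k_i$. It follows that $2\pi|k_im_j-k_jm_i|\le6$, so $k_im_j=k_jm_i$. If $M\not\equiv0$, the $m_i$ have no common factor, so $k_i=km_i$ for one integer $k$. Since $|\theta_1|\le\pi$, we have $k=0$. Thus all $|\chi_i|\le1$, as is also the case when $M\equiv0$. □

For integers $m,j$, define a *cell* and its *window* by
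$$C(m,j)=\{x:M=m,\ j<Y\le j+1\},\qquad\phi(x)=\mathbf 1[M=m]\,e^{-(Y-j)^2}.$$
The cell is *central* if $|m-\mathbb EM|\le10\sqrt L\,\sigma_M$ and $|j-\mathbb EY|\le10\sqrt L\,\sigma_Y+1$. By (a) and Bernstein's inequality, the central cells have total probability at least $1-\delta$.

### 6.2 The Mass of a Window

The next proof is the classical Fourier proof of the local limit theorem, applied after a small tilt.

**Lemma 6.2.** *If $Y\not\equiv0$ and $C(m,j)$ is central, then $\mathbb E\phi=O\big(\mu(C(m,j-1))\big)$.*

*Proof.* Assume $M\not\equiv0$; otherwise omit that coordinate throughout. Below, $o(1)$ refers to $L\to\infty$ and is uniform over instances.

Let $\eta_1=(m-\mathbb EM)/\sigma_M^2$ and $\eta_2=(j-\mathbb EY)/\sigma_Y^2$. Let $\mu'$ be the product distribution proportional to $\mu(x)e^{\eta_1M+\eta_2Y}$. The log-odds of item $i$ change by $\ell_i=\eta_1m_i+\eta_2y_i$. By (a),
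$$|\ell_i|=O(L^{-3/2}),\qquad\sum_iv_i\ell_i^2=O(L),\qquad p_i'=p_i+v_i\ell_i+O(v_i\ell_i^2).$$
So under $\mu'$, the vector $((M-m)/\sigma_M,\,(Y-j)/\sigma_Y)$ has mean $o(1)$ and covariance matrix $I+o(1)$. Its centered summands have size $o(1)$. Its characteristic function is therefore $e^{-|\zeta|^2/2}+o(1)$, uniformly for bounded $\zeta$.

Let $h$ be one of the functions of Fact 2.3, with transform $\hat h$. For any integer $j'$, Fourier inversion gives
$$\mathbb E'\big[\mathbf 1[M=m]\,h(Y-j')\big]=\frac1{4\pi^2}\int_{-\pi}^{\pi}\!\int_{-4\pi}^{4\pi}\hat h(\theta_2)\,\mathbb E'e^{\mathrm i\theta_1(M-m)+\mathrm i\theta_2(Y-j')}\,d\theta_2\,d\theta_1.$$
Put $\zeta=(\sigma_M\theta_1,\sigma_Y\theta_2)$. By (b) and (2.2), the inner expectation has modulus at most $e^{-\Omega(|\zeta|^2)}+e^{-\Omega(L^4)}$. The second term is $o(1/(\sigma_M\sigma_Y))$.

Taking $h=h_+$ shows that $\mu'(C(m,j'))=O(1/(\sigma_M\sigma_Y))$ for every $j'$. Now take $h=h_-$ and $j'=j-1$. For bounded $\zeta$, the integrand is $\frac12e^{-|\zeta|^2/2}+o(1)$. Dominated convergence gives $\mu'(C(m,j-1))=\Omega(1/(\sigma_M\sigma_Y))$.

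On the event $M=m$, the ratio $\mu/\mu'$ is proportional to $e^{-\eta_2Y}$, and $|\eta_2|\le1$. Hence $\mu(C(m,j+l))=O(e^{|l|})\,\mu(C(m,j-1))$ for all $l$. Summing against the Gaussian factor in $\phi$ proves the lemma. □

### 6.3 Fourier Coefficients of a Window

**Lemma 6.3.** *Let $\phi$ be the window of a central cell, and let $\eta=\varepsilon/\tilde O(1)$. Given $\tilde O(1/\varepsilon)$ thresholds $\tau$, we can compute every $\mathbb E[\phi\cdot\mathbf 1[S\le\tau]]$ to within $\eta\,\mathbb E\phi+O(\delta)$, in total time $\tilde O(n+\varepsilon^{-1-\gamma})$.*

*Proof.* Let $\phi^\circ\le2$ be the periodization of $\phi$ with period $N_1=\lceil L\sigma_M\rceil+1$ in $M$ and period $N_2=\lceil L\sigma_Y\rceil+L$ in $Y$. On central cells $0\le\phi^\circ-\phi=O(\delta)$, so $\mathbb E|\phi^\circ-\phi|=O(\delta)$.

By Proposition 4.1 and Lemma 2.4, each condition $S\le\tau$ is equivalent to $a'\cdot x\le\tau'$, where the $a'_i$ and $\tau'$ are short integers. We apply Theorem 3.1 to the measure
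$$\nu(s)=\tfrac12\,\mathbb E\big[\phi^\circ\cdot\mathbf 1[a'\cdot x=s]\big],$$
with a suitable $B=\tilde O(1)$, $B\ge10L$. It remains to answer a query $\xi$ of length $K$ in time $\tilde O(n+K)$.

We have an explicit Fourier series $\phi^\circ=\sum_\theta c_\theta e^{\mathrm i(\theta_1M+\theta_2Y)}$. Here $\theta_1\in\frac{2\pi}{N_1}\mathbb Z\cap(-\pi,\pi]$ and $\theta_2\in\frac{2\pi}{N_2}\mathbb Z$, and $|c_\theta|=\sqrt\pi\,e^{-\theta_2^2/4}/(N_1N_2)$. Thus $\sum_\theta|c_\theta|=O(1)$, and terms with $|\theta_2|>B$ can be dropped. For each $|k|\le K$ we need $\sum_\theta c_\theta\varphi_k(\theta)$, where
$$\varphi_k(\theta)=\prod_i(1+t_i),\qquad t_i=p_i(e^{\mathrm i\chi_i}-1),\qquad\chi_i=2\pi k\xi a_i'+\theta_1m_i+\theta_2y_i.$$
Define $q\geq0$ by $q^2=\sum_iv_i|e^{\mathrm i\chi_i}-1|^2$. By (2.2), $|\varphi_k(\theta)|\le e^{-q^2/2}$. So terms with $q>B$ can also be dropped.

**Preprocessing.** Consider a sum $\sum_ip_i^re^{\mathrm il\chi_i}$ with $r,|l|=\tilde O(1)$. Expand $e^{\mathrm il(\theta_1m_i+\theta_2y_i)}$ in powers of $\theta_1$ and $\theta_2$. The exponent has size $\tilde O(1)$, so $\tilde O(1)$ terms suffice. Fact 2.1 computes the coefficient of each term for all $k$ in time $\tilde O(n+K)$. Afterwards, for any $k$ and $\theta$, we can evaluate $q$ and any power sum $T_r=\sum_it_i^r$ with $r=\tilde O(1)$ in time $\tilde O(1)$.

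**Evaluating one term.** Suppose $q=O(B)$. Since $p_i\le1/2$, we have $\sum_i|t_i|^2\le q^2$. Consider the entire function
$$R(z)=\prod_i(1+zt_i)e^{-zt_i}.$$
Near $0$ it equals $\exp\big(\sum_{r\ge2}(-1)^{r+1}T_rz^r/r\big)$, so its first $r$ Taylor coefficients can be computed from $T_2,\dots,T_r$. The inequality $|(1+u)e^{-u}|\le e^{|u|^2/2}$ gives $|R|\le e^{2q^2}$ on $|z|=2$. The $r$th coefficient is therefore at most $e^{2q^2}2^{-r}$. Since $\varphi_k(\theta)=e^{T_1}R(1)$ and $|e^{T_1}|\le1$, summing $O(B^2)$ coefficients gives $\varphi_k(\theta)$ in time $\tilde O(1)$.

**Finding the terms.** Fix $k$. By (c), one of $\theta_1,\theta_2$ takes only $\tilde O(1)$ values, and we enumerate them. Write $\vartheta$ for the other coordinate and $\sigma$ for its standard deviation. If $\sigma=0$, we enumerate $\vartheta$ as well.

Otherwise, $q$ is $\sigma$-Lipschitz in $\vartheta$. Also, the triangle inequality gives
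$$q(\vartheta)+q(\vartheta')\ge\sigma|\vartheta-\vartheta'|/2\qquad\text{when }|\vartheta-\vartheta'|\le1/(3L).\tag{6.1}$$
Repeatedly bisect $[-B,B]$, until the intervals have length at most $1/\sigma$. Keep an interval of length $\Delta$ only if $q\le B+\sigma\Delta$ at its midpoint. No point with $q\le B$ is discarded.

By (6.1), two kept midpoints within $1/(3L)$ of each other are within $4B/\sigma+4\Delta=O(B\Delta)$ of each other. So only $\tilde O(1)$ intervals are kept at each depth. Each final interval contains $O(L)$ grid points. The total time for each $k$ is $\tilde O(1)$. □

## 7 Proof of Theorem 1.1

Apply Lemma 2.5, Proposition 4.1 and Lemma 6.1. Let $E$ be the exceptional set, and put $\kappa=\lceil2p(E)+10L\rceil$. Compute $F$ by Proposition 5.1. As in Section 6, $x$ and $S$ refer to the core.

We may ignore the following solutions, since each kind numbers at most $\delta\Phi$:

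- those using more than $\kappa$ exceptional items, by (2.1);
- those using an item of weight above $10L$, since $ne^{-10L}\le\delta$;
- those of total weight below $b-10L$, since each has probability at least $e^{10L}/\Phi$;
- those whose core part is not in a central cell.

Every other solution has $b-10L(\kappa+1)\le S\le b$. On the cell $C=C(m,j)$ we have $s_0<S\le s_0+w$, where $s_0=\alpha m+wj$. Call a central cell *relevant* if $b-10L(\kappa+1)-1\le s_0\le b$. By Lemma 6.1(c), there are $\tilde O(1)$ relevant cells. We conclude that
$$\sum_{C\text{ relevant}}Z_C=(1\pm O(\varepsilon))Z,\qquad\text{where }Z_C=\sum_{x\in C}F(b-S).$$
Let $\eta$ be $\varepsilon$ divided by the number of relevant cells.

Fix a relevant cell. Put $\Xi=\prod_{i\notin E}(1+e^{-a_i})$, so that $\mu(x)=e^{-S}/\Xi$. Then
$$Z_C=\Xi e^{s_0}\,\mathbb E[\phi\cdot G(S)],\qquad G(s)=\mathbf 1[s_0<s\le s_0+w]\;e^{s-s_0+(s-s_0)^2/w^2}\,F(b-s).$$
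Since $N_E(s)\le e^s\prod_{i\in E}(1+e^{-a_i})$, we have
$$\Xi e^{s}F(b-s)=O(\Phi)\qquad\text{for all }s.\tag{7.1}$$

If $Y\equiv0$, then $S=\alpha m$ wherever $\phi\ne0$, and we only need $\mathbb E\phi$. The coefficient $k=0$ in the proof of Lemma 6.3 gives it to within $O(\delta)$. By (7.1), this determines $Z_C$ to within $O(\delta\Phi)$.

Otherwise, replace the exponential factor in $G$ by a function constant on each of $\lceil1/\varepsilon\rceil$ equal subintervals of $(s_0,s_0+w]$. This changes $Z_C$ by a factor $1\pm O(\varepsilon)$. Now $G$ is a combination of $\tilde O(1/\varepsilon)$ indicators $\mathbf 1[s\le\tau]$. The absolute values of its coefficients sum to its total variation, which is $O(F(b-s_0))$. So Lemma 6.3 estimates the modified sum with error
$$O\big(\Xi e^{s_0}F(b-s_0)\,(\eta\,\mathbb E\phi+\delta)\big).$$

The term containing $\delta$ is $O(\delta\Phi)$ by (7.1). For the other term, note that every point of $C(m,j-1)$ has $s_0-1<S\le s_0$. Lemma 6.2 therefore gives $\Xi e^{s_0}\,\mathbb E\phi=O(|C(m,j-1)|)$. Each point of that cell extends to at least $N_E(b-s_0)$ solutions, so
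$$|C(m,j-1)|\,F(b-s_0)=O(Z).$$
The error for the cell is thus $O(\eta Z+\delta\Phi)$. Summing over the relevant cells gives $O(\varepsilon Z)$.

Apart from Proposition 5.1, every step takes time $\tilde O(n+\varepsilon^{-1-\gamma})$. Running the algorithm with $\varepsilon$ smaller by a constant factor, and scaling the estimate up by $1+\varepsilon/2$, gives an $\varepsilon$-approximation. □
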